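\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\R}{\mathbb R}
\newcommand{\vn}{\mathbf n}
\newcommand{\vm}{\mathbf m}
\newcommand{\ve}{\mathbf e}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Non-intersecting Brownian motions at arbitrary temperature:
rational spectral curves and the Painlev\'e II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

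\begin{document}
\maketitle

\begin{abstract}
We study $n$ non-intersecting Brownian motions with $p$ starting points and $q$
ending points, for arbitrary $p$, $q$, multiplicities and temperature. As
$n\to\infty$ the paths split into groups, each described by a rational curve. We
prove that the groups and their curves form the unique solution of an explicit
finite system of equations and inequalities. This gives the limiting density at
every time and the limits of the recurrence coefficients of the associated multiple
Hermite polynomials. Whenever two groups touch, the coefficients that couple them are
governed by the Hastings-McLeod solution of Painlev\'e II. These results extend those
of Delvaux and Kuijlaars for two ellipses. The proofs use total positivity and
isomonodromy equations in place of a steepest descent analysis.
\end{abstract}

\section{Introduction and statement of results}

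\subsection{Non-intersecting Brownian motions}

Fix real numbers $a_1<\cdots<a_p$ and $b_1<\cdots<b_q$. Take $n$ Brownian bridges on
$[0,1]$, of variance $1/N$ per unit time, conditioned not to meet for $0<t<1$. Of
these, $n_k$ start at $a_k$ and $m_l$ end at $b_l$. Put
\[
w_{1,k}(x)=e^{-\frac N{2t}(x^2-2a_kx)},\qquad
w_{2,l}(x)=e^{-\frac N{2(1-t)}(x^2-2b_lx)}.
\]
The positions at time $t$ form a determinantal process. Its kernel $K_n$ is the
projection onto the span of the $x^jw_{1,k}$, $j<n_k$, along the annihilator of the
$x^jw_{2,l}$, $j<m_l$, see \cite{DaK}. We let $n,N\to\infty$ with
\begin{equation}\label{data}
n_k/N\to\mu_k>0,\qquad m_l/N\to\nu_l>0,\qquad T:=\sum_k\mu_k=\sum_l\nu_l .
\end{equation}
We call $d=(a,b,\mu,\nu)$ the \emph{data} and $T$ the \emph{temperature}.

For $p=1$ or $q=1$ the limiting density is given by Pastur's equation, see
\cite{Pas,Ora}. For $p=q=2$ and $n_k=m_k$, Delvaux and Kuijlaars \cite{DK} proved that
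the paths fill two ellipses when the endpoints are far enough apart. They also found
Painlev\'e II asymptotics for the recurrence coefficients when the ellipses touch.
The time of tangency was treated in \cite{DKZ}, and the local process there in
\cite{DKZ,FV,Joh}. Smaller separation was solved in \cite{DKV} for equal
multiplicities. For general $p$ and $q$, the paper \cite{DK2} gives the density at a
fixed time when $T$ is small enough and the graph of transitions is connected.

For general boundary data the limit shape is described by Matytsin's variational
problem \cite{Mat,GZ,Gui}, which has few known explicit solutions; see the list in
\cite{MM}. Huang \cite{Hua} attaches a genus zero surface to this problem and proves
edge universality, under assumptions that exclude atomic ending data. A matrix model
is given in \cite{Kos}, and the spectral curve formalism is reviewed in \cite{EO}.

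Here we determine the limit for all data. The answer resembles the rational
curves that Kenyon and Okounkov \cite{KO} found for lozenge tilings of polygons.

\subsection{Blocks and their separation}

\begin{definition}\label{defblock} (Block)
Let $I\subset\{1,\ldots,p\}$ and $J\subset\{1,\ldots,q\}$ be non-empty intervals. A
\emph{block} on $(I,J)$ is a pair of real rational functions
\begin{equation}\label{param}
\alpha(w)=\alpha_0+\sum_{l\in J}\frac{s_l}{v_l-w},\qquad
\beta(w)=\beta_0+\sum_{k\in I}\frac{r_k}{w-u_k},
\end{equation}
with $r_k,s_l>0$ and real $u_k<v_l$, such that for all $k\in I$ and $l\in J$
\begin{equation}\label{system}
\alpha(u_k)=a_k,\quad \beta(v_l)=b_l,\quad r_k\alpha'(u_k)=\mu_k,\quad
-s_l\beta'(v_l)=\nu_l .
\end{equation}
We identify blocks that differ by a M\"obius change of the variable $w$.
\end{definition}

Write $A=\diag(a_k)$ and $B=\diag(b_l)$, restricted to $I$ and $J$ when we deal with
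one block. To a block we attach
\begin{equation}\label{cauchy}
U_{kl}=\frac{\sqrt{r_ks_l}}{v_l-u_k},\qquad h_k(w)=\frac{\sqrt{r_k}}{w-u_k},\qquad
\chi_l(w)=\frac{\sqrt{s_l}}{v_l-w}.
\end{equation}
The matrix $U$ does not depend on the choice of $w$, and $(U_{kl}^2)$ has row sums
$\mu_k$ and column sums $\nu_l$. Partial fractions give
\begin{equation}\label{null}
U\chi=(\alpha-A)h,\qquad U^Th=(\beta-B)\chi .
\end{equation}
So $h$ is an eigenvector of $A+U(\beta-B)^{-1}U^T$ with eigenvalue $\alpha$. Its
entries have one sign on the two arcs of $\R\cup\{\infty\}$ that join the $u_k$ to the
$v_l$. By the Perron-Frobenius theorem, these arcs are the graphs of the largest
eigenvalue $\alpha^+(\beta)$ for $\beta>\max_Jb_l$ and of the smallest eigenvalue
$\alpha^-(\beta)$ for $\beta<\min_Jb_l$. Both functions decrease, and
$(\alpha^+)''>0>(\alpha^-)''$.

\begin{definition} (Chain; large and critical separation)
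A \emph{chain} consists of partitions $I_1<\cdots<I_R$ of $\{1,\ldots,p\}$ and
$J_1<\cdots<J_R$ of $\{1,\ldots,q\}$, and a block on each $(I_j,J_j)$, such that
\begin{equation}\label{gap}
g_j:=\max_\beta\,\bigl(\alpha^-_{j+1}(\beta)-\alpha^+_j(\beta)\bigr)\ge0,\qquad 1\le j<R .
\end{equation}
Here $\beta$ runs over the gap between the ending points of the two blocks, and we
call the maximizer $\beta_j^*$. The $j$th \emph{cut} has \emph{large separation} if
$g_j>0$ and is \emph{critical} if $g_j=0$.
\end{definition}

\begin{theorem}\label{thchain} (Existence and uniqueness)
For all data there is exactly one chain.
\end{theorem}

\subsection{The limiting density}

For a block put $x_t(w)=(1-t)\alpha(w)+t\beta(w)$. This function takes every real
value between two consecutive $u_k$ and between two consecutive $v_l$. So for real $x$
the equation $x_t(w)=x$ has at most one root with $\Im w>0$. Our first main result is
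the following.

\begin{theorem}\label{thdensity} (Limiting density)
Assume \eqref{data}. For every $t\in(0,1)$ the measure $\frac1nK_n(x,x)\,dx$ converges,
weakly and in moments, to the measure with density
\[
\varrho_t(x)=\frac1{\pi T}\sum\Im\bigl(\alpha(w)-\beta(w)\bigr).
\]
The sum is over those blocks of the chain for which $x_t(w)=x$ has a root with
$\Im w>0$, and $w$ is that root.
\end{theorem}

A point $(\alpha,\beta)$ on the graph of $\alpha_j^+$ gives a line $x=(1-t)\alpha+t\beta$
that lies above the $j$th group of paths. Similarly, points on the graph of
$\alpha^-_{j+1}$ give lines below the next group. So \eqref{gap} provides a straight line
between consecutive groups.

A block with $|I|=|J|=1$ is a hyperbola $(\alpha-a_k)(\beta-b_l)=\mu_k$, and it gives a
semicircle law. Computing $g_j$ for two hyperbolas, we obtain the decoupling
theorem of \cite{DK} for any number of groups and at all times.

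\begin{corollary} (Ellipses)
Let $p=q$ and $\mu_k=\nu_k$. The chain consists of $p$ hyperbolas if and only if
\[
(a_{k+1}-a_k)(b_{k+1}-b_k)\ge(\sqrt{\mu_k}+\sqrt{\mu_{k+1}})^2,\qquad 1\le k<p .
\]
In that case $\varrho_t$ is the sum of the semicircle laws of mass $\mu_k/T$, center
$(1-t)a_k+tb_k$ and radius $2\sqrt{\mu_kt(1-t)}$.
\end{corollary}

\subsection{Limits of the recurrence coefficients}

Let $Y$ solve the Riemann-Hilbert problem of \cite{DaK}. It is analytic off $\R$, has the
jump $Y_+=Y_-\left(\begin{smallmatrix}I&W\\0&I\end{smallmatrix}\right)$ with
$W_{kl}=w_{1,k}w_{2,l}$, and
\[
Y(z)=\bigl(I+z^{-1}(c_{i,j})_{i,j=1}^{p+q}+O(z^{-2})\bigr)
\diag(z^{n_1},\ldots,z^{n_p},z^{-m_1},\ldots,z^{-m_q}).
\]
By \cite[Section 5]{DK}, the off-diagonal recurrence coefficients of the multiple
Hermite polynomials are the products $c_{i,j}c_{j,i}$. The diagonal ones are
$(1-t)a_k+tb_l-\sum_{k'\ne k}c_{k,k'}c_{k',p+l}/c_{k,p+l}$. We say that the index $k$ or
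$p+l$ belongs to the $j$th block if $k\in I_j$ or $l\in J_j$. Denote the poles and
residues of $x_t$ by
\[
w_k=u_k,\quad z_k=tr_k,\qquad w_{p+l}=v_l,\quad z_{p+l}=-(1-t)s_l .
\]

\begin{theorem}\label{threc} (Limits of the recurrence coefficients)
Assume \eqref{data} and let $i\neq j$. If $i$ and $j$ belong to the same block, then
\[
c_{i,j}c_{j,i}\to-\frac{z_iz_j}{(w_i-w_j)^2},
\]
and otherwise $c_{i,j}c_{j,i}\to0$. If $k$ and $p+l$ belong to the same block and $k'\ne k$,
then $c_{k,k'}c_{k',p+l}/c_{k,p+l}$ tends to
$z_{k'}(v_l-u_k)/((u_{k'}-u_k)(v_l-u_{k'}))$ for $k'$ in that block, and to $0$ for other $k'$.
\end{theorem}

\begin{remark} (Small separation for two groups)
Let $p=q=2$ and $\mu_k=\nu_k$, and suppose that there is a single block. From \eqref{cauchy}
one checks that $(a_2-a_1)(b_2-b_1)\prod U_{kl}=(UU^T)_{12}(U^TU)_{12}\det U$. So
$c_{1,4}c_{4,1}\to t(1-t)x$, where $x\in(0,\min\mu_k)$ is the unique solution of
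\[
(a_2-a_1)(b_2-b_1)=\bigl(\sqrt{\mu_1-x}+\sqrt{\mu_2-x}\bigr)^2
\Bigl(1-\frac{x}{\sqrt{(\mu_1-x)(\mu_2-x)}}\Bigr).
\]
For $\mu_1=\mu_2=1/2$ this is the value stated in \cite{DK}.
\end{remark}

\subsection{Painlev\'e II asymptotics at critical separation}

If no cut is critical, the chain depends analytically on the temperature; see
Section~\ref{secconst}. So every phase transition in $T$ occurs at data with a critical
cut. Our second main result describes all of them.

Let the $j$th cut be critical. At the point of tangency $\beta=\beta_j^*$, normalize the
vectors $(h,\chi)$ of blocks $j$ and $j+1$ so that $h$ is positive and has unit length in
each block. Put $\zeta_k=th_k^2$, $\zeta_{p+l}=-(1-t)\chi_l^2$, and
\[
\kappa_j=(\alpha_j^+-\alpha^-_{j+1})''(\beta^*_j)>0,\qquad
\Delta_j=\sum_{k\in I_{j+1}}a_kh_k^2-\sum_{k\in I_j}a_kh_k^2>0 .
\]
Let $\mathsf q$ be the Hastings-McLeod solution \cite{HM} of
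$\mathsf q''=\xi\mathsf q+2\mathsf q^3$, singled out by $\mathsf q(\xi)\sim\mathrm{Ai}(\xi)$ as
$\xi\to+\infty$.

\begin{theorem}\label{thPII} (Painlev\'e II asymptotics)
Fix any data and $\Lambda\in\R$, and suppose that
\[
\frac{n_k}N=\mu_k(1+\Lambda N^{-2/3})+O(N^{-1}),\qquad
\frac{m_l}N=\nu_l(1+\Lambda N^{-2/3})+O(N^{-1}).
\]
Suppose also that as many paths start below each critical cut as end below it. If the
$j$th cut is critical, $i$ belongs to block $j$ and $i'$ to block $j+1$, then for every
$t\in(0,1)$
\[
c_{i,i'}c_{i',i}=-\Bigl(\frac2{\kappa_jN}\Bigr)^{2/3}
\bigl(\zeta_i\zeta_{i'}\,\mathsf q(\xi_j)^2+o(1)\bigr),\qquad
\xi_j=-\Bigl(\frac2{\kappa_j}\Bigr)^{1/3}\Delta_j\Lambda .
\]
\end{theorem}

Several cuts may be critical at once. For two ellipses we have $\Delta_1=a_2-a_1$,
$h_k^2=1$, $\chi_l^2=(a_2-a_1)/(b_2-b_1)$ and
$\kappa_1=2(\sqrt{\mu_1}+\sqrt{\mu_2})^4/((b_2-b_1)^3\sqrt{\mu_1\mu_2})$. This gives back the
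constants of \cite{DK}.

\begin{remark}
For two ellipses the steepest descent analysis of \cite{DK} also gives pointwise
convergence of the density, and an error $O(n^{-1})$ in Theorem~\ref{thPII}. We do not
prove these refinements in general, and we do not treat local statistics.
\end{remark}

\subsection{The Lax matrices}

Let $\tau(\vn,\vm)$ be the determinant with entries
$N^{-i-j}\partial_a^i\partial_b^je^{Nab}$ at $(a_k,b_l)$. Its rows $(k,i)$, $i<n_k$, and columns
$(l,j)$, $j<m_l$, are in lexicographic order. It is positive, since $e^{ab}$ is extended
totally positive \cite{Kar}. Define the $p\times q$ \emph{Lax matrices}
\[
U_{kl}=\frac{\tau(\vn+\ve_k,\vm+\ve_l)}{\tau(\vn,\vm)},\qquad
V_{kl}=\frac{\tau(\vn-\ve_k,\vm-\ve_l)}{\tau(\vn,\vm)},
\]
and put $S=UV^T$ and $L(y)=A+U(y-B)^{-1}V^T$. Exchanging starting and ending points
transposes $U$ and $V$. A \emph{gauge transformation} replaces $(U,V)$ by
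$(GUG',G^{-1}VG'^{-1})$, where $G$ and $G'$ are positive diagonal matrices. The next two
propositions hold in every gauge that does not depend on $a$.

\begin{proposition}\label{proplax} (Positivity and deformation equations)
\begin{enumerate}
\item[\rm(a)] All minors of $U$ and $V$ are positive. The matrix $(U_{kl}V_{kl})$ has row sums
$n_k/N$ and column sums $m_l/N$.
\item[\rm(b)] There is a solution $f=(f_1,\ldots,f_p)^T$ of $N^{-1}f'=L(y)f$ whose entries
vanish on $\R$ exactly at the $b_l$. For $k<k'$ the ratio $f_{k'}/f_k$ extends to a positive
function on $\R$ that equals $U_{k'l}/U_{kl}$ at $b_l$. It is increasing if $q\ge2$.
\item[\rm(c)] Let the starting points move with $da_k/d\sigma=\theta_k/N$, and put
$E=\diag(\theta_k)$. Then, with a dot for $d/d\sigma$,
\begin{equation}\label{flow}
\dot U=EUB+\Omega U,\qquad \dot V=-EVB-\Omega^TV,
\end{equation}
where $\Omega_{kk}=0$ and $\Omega_{kk'}=\frac{\theta_{k'}-\theta_k}{a_{k'}-a_k}S_{kk'}$.
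\end{enumerate}
\end{proposition}

\begin{proposition}\label{proplink} (Recurrence coefficients and moments)
\begin{enumerate}
\item[\rm(a)] After conjugation of $(c_{i,j})$ by a diagonal matrix,
$c_{k,p+l}=U_{kl}$, $c_{p+l,k}=t(1-t)V_{kl}$, and for $k\ne k'$, $l\ne l'$,
\[
c_{k,k'}=\frac{t\,(UV^T)_{kk'}}{a_{k'}-a_k},\qquad
c_{p+l,p+l'}=\frac{(1-t)(V^TU)_{ll'}}{b_{l'}-b_l}.
\]
\item[\rm(b)] For a polynomial $F$, the number $\frac tN\int F'(x)K_n(x,x)\,dx$ is a fixed
polynomial in $1/N$ and the entries of $A,B,U,V$. At $1/N=0$ it equals the coefficient of
$z^{-1}$ at infinity in
\[
\tr F\bigl((1-t)z+tB+tV^T(z-A)^{-1}U\bigr).
\]
\end{enumerate}
\end{proposition}

The differential equation and the sum rules are equivalent to those in
\cite[Section 5]{DK}. The flows \eqref{flow} are isomonodromy equations of the type studied
in \cite{JMMS,Har}. What we add is the use of positivity, which makes their limits rigid.

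\subsection{Outline of the paper}

In Section~\ref{seclimit} we show that every limit point of the Lax matrices comes from
a chain. Theorems \ref{thchain}, \ref{thdensity} and \ref{threc} follow in
Section~\ref{secproofs}. Section~\ref{secPII} proves Theorem~\ref{thPII} by analyzing
\eqref{flow} near a degenerate equilibrium. The two propositions are proved in
Section~\ref{secalg}, independently of the rest.

\section{Large $n$ analysis of the Lax matrices}\label{seclimit}

\subsection{Limit points and their components}

A gauge transformation conjugates
$Z=\left(\begin{smallmatrix}0&U\\V^T&0\end{smallmatrix}\right)$ by a diagonal matrix. Suppose
that all minors of $U$ and $V$ are non-negative and that $\tr S<4T$. Then $S$ is totally
non-negative, so its eigenvalues are non-negative \cite{Kar}. Hence the spectral radius of
$Z$ is less than $2\sqrt T$. Conjugating $Z$ by the diagonal matrix built from the positive
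vector $(2\sqrt T-Z)^{-1}(1,\ldots,1)^T$ makes all its entries at most $2\sqrt T$.

Fix the data $d$. Let $\cX$ be the set of all limits of gauge transforms of Lax matrices,
along all sequences with $N\to\infty$ whose data converge to $d$. The points $a_k,b_l$ may
vary along these sequences. The set $\cX$ is non-empty, closed and gauge invariant, and
each of its elements has a gauge transform in a fixed compact subset.

Call \eqref{flow} the \emph{frozen flow} when $a$ is held fixed on its right-hand side. A
bounded change of $\sigma$ moves $a$ by $O(1/N)$. So the frozen flow starting in $\cX$ stays in
$\cX$ for small $|\sigma|$.

\begin{lemma}\label{lemcomp} (Components)
Let $(U,V)\in\cX$. The strongly connected components of the directed graph of $Z$ are of the
form $I_j\cup J_j$, with intervals $I_1<\cdots<I_R$ and $J_1<\cdots<J_R$. Both $U$ and $V$ are
positive on each $I_j\times J_j$. The block diagonal part of $(U,V)$ is a limit of gauge
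transforms of $(U,V)$.
\end{lemma}

\begin{proof}
The graph has an edge $k\to l$ if $U_{kl}>0$, and an edge $l\to k$ if $V_{kl}>0$. Suppose that
$U_{kl}=0$, and run the frozen flow with $\theta=\ve_{k'}$, $k'\ne k$. Since $U_{kl}$ stays
non-negative for both signs of $\sigma$, its derivative vanishes. Hence $S_{kk'}U_{k'l}=0$. In
the same way $V_{kl}=0$ implies $V_{k'l}S_{k'k}=0$. So a path of length three can be replaced by
an edge, and therefore so can any path of odd length. Every vertex lies on a cycle of length
two, because $\mu_k,\nu_l>0$. Thus each component is a complete bipartite graph with edges in
both directions.

Let $k<k'$ and $l'<l$, with $k,l$ in one component and $k',l'$ in one component. Then
$U_{kl'}U_{k'l}\ge U_{kl}U_{k'l'}>0$, and likewise for $V$, so the two components coincide. Hence
the components are intervals, ordered in the same way on both sides. For the last claim, rank
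the components so that all edges between them increase the rank. Then conjugate $Z$ by the
diagonal matrix with entries $\eps^{\mathrm{rank}}$, so that these edges tend to $0$ with $\eps$.
\end{proof}

For the rest of this section we fix a block diagonal $(U,V)\in\cX$, and a sequence of gauge
transformed Lax matrices that converges to it. We write $L_I$ for the restriction of $L$ to a
component $I\cup J$.

\subsection{Singular points of the spectral curve}

Let $k_0,k_0+1\in I$ and $l_0,l_0+1\in J$.

\begin{lemma}\label{lemcross} (Crossing points)
There is a point $(\alpha,\beta)\in(a_{k_0},a_{k_0+1})\times(b_{l_0},b_{l_0+1})$ such that $\alpha$ is an
eigenvalue of $L_I(\beta)$ with two eigenvectors of the following kind. The first is a positive right
eigenvector $\psi$. The second is a left eigenvector $\psi^*$ that is positive for $k\le k_0$ and
negative for $k>k_0$.
\end{lemma}

\begin{proof}
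For finite $n$, let $y(\alpha)$ be the smallest maximizer of $|f_{k_0}(y)|e^{-N\alpha y}$ on
$[b_{l_0},b_{l_0+1}]$. It is a non-increasing function of $\alpha$. Exchanging starting and ending
points gives a non-increasing function $\tilde y(\beta)$ with values in $[a_{k_0},a_{k_0+1}]$. The
composition $\tilde y\circ y$ is a non-decreasing map of this interval into itself, so it has a fixed
point $\alpha_n$. Put $\beta_n=y(\alpha_n)$, and pass to a subsequence with
$(\alpha_n,\beta_n)\to(\alpha,\beta)$.

By Proposition~\ref{proplax}(b), on $[b_{l_0},b_{l_0+1}]$ the ratio $f_k/f_{k_0}$ lies between its values
$U_{kl}/U_{k_0l}$ for $l=l_0$ and $l=l_0+1$. So it is bounded above and below for $k\in I$, and tends to $0$
uniformly for $k\notin I$. At the maximizer we have $\alpha_n=(Lf)_{k_0}/f_{k_0}$. The right-hand side has
poles at $b_{l_0}$ and $b_{l_0+1}$, with bounded coefficients that stay away from $0$. Hence $\beta$ is an
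interior point.

The functions $e^{-\alpha_n\sigma}f(\beta_n+\sigma/N)/f_{k_0}(\beta_n)$ are non-negative and uniformly bounded. A
subsequence converges to a bounded solution of $\dot\phi=(L_I(\beta)-\alpha)\phi$ on $\R$. Its entries are
comparable to $\phi_{k_0}\ge0$, and $\phi_{k_0}(0)=1$. A bounded solution is a trigonometric polynomial. Its
mean value $\psi$ is therefore positive, and it lies in the kernel of $L_I(\beta)-\alpha$.

By symmetry, $\alpha$ is also an interior point, and there is a positive vector $\tilde\psi$ on $J$ with
$(B+U^T(\alpha-A)^{-1}V)\tilde\psi=\beta\tilde\psi$. Take $\psi^*=(\alpha-A)^{-1}V\tilde\psi$.
\end{proof}

\begin{lemma}\label{lemcorank} (Corank)
At the point of Lemma~\ref{lemcross} we have $\adj(\alpha-L_I(\beta))=0$.
\end{lemma}

\begin{proof}
Take $\theta_k=0$ for $k\le k_0$ and $\theta_k=1$ for $k>k_0$, and put $\Sigma=1-2E$. If the adjugate is not
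zero, it is a multiple of $\psi\psi^{*T}$. Then $X=\pm\adj(\alpha-L_I(\beta))\Sigma$ has positive entries for one
choice of the sign. Put $\ell_1=\tr(1-E)X$ and $\ell_2=\tr EX$.

Along the frozen flow, $\dot L=[\beta E+\Omega,L]$ by direct calculation. Here $\Omega\ge0$ and
$\Sigma\Omega\Sigma=-\Omega$. So $\det(\alpha-L_I(\beta))$ is conserved, and
\[
\dot X=\beta[E,X]+\Omega X+X\Omega,\qquad \dot\ell_1=\dot\ell_2=\tr\Omega X .
\]
In particular, $X\ge0$ is preserved forward in time.

Keep $\alpha$, $\beta$ and the sign fixed. Consider the elements of $\cX$ that have no edges between $I\cup J$
and its complement, that satisfy $\det(\alpha-L_I(\beta))=0$ and $X\ge0$, and for which $\ell_1$ and $\ell_2$ are at
least their present positive values. This set is closed, gauge invariant and forward invariant. So $\ell_1$
attains a maximum on it, and there $\tr\Omega X=0$.

At the maximum there are $k\le k_0<k'$ with $X_{kk}X_{k'k'}>0$. Since $X$ has rank one, $X_{kk'}X_{k'k}>0$. So the
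graph has paths from $k$ to $k'$ and back. Lemma~\ref{lemcomp} gives $S_{kk'}>0$, whence $\tr\Omega X>0$. This is a
contradiction.
\end{proof}

\subsection{Rational parametrization}

Define
\begin{equation}\label{defP}
M(\alpha,\beta)=\begin{pmatrix}\alpha-A&-U\\-V^T&\beta-B\end{pmatrix},\qquad P=\det M .
\end{equation}
We use B\'ezout's theorem in $\mathbb P^1\times\mathbb P^1$: curves of bidegrees $(p,q)$ and $(p',q')$ without a
common component meet in $pq'+qp'$ points, counted with multiplicity.

\begin{proposition}\label{propblock}
On each component, $(U,V)$ is gauge equivalent to a pair of equal matrices of the form \eqref{cauchy}, for a
block on $(I,J)$.
\end{proposition}

\begin{proof}
Restrict to the component and write $p=|I|$, $q=|J|$. The curve $\Gamma=\{P=0\}$ has bidegree $(p,q)$. Its points at
infinity are the smooth points $\mathbf u_k=(a_k,\infty)$ and $\mathbf v_l=(\infty,b_l)$, where
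\begin{equation}\label{asymptotes}
\beta\sim\mu_k/(\alpha-a_k),\qquad \alpha\sim\nu_l/(\beta-b_l),
\end{equation}
respectively. So $\Gamma$ is reduced and contains no horizontal or vertical line. Each irreducible component
contains some $\mathbf u_k$ and some $\mathbf v_l$. By Lemma~\ref{lemcorank}, $\mathcal A=\adj M$ vanishes at $(p-1)(q-1)$
distinct finite points, and these are singular points of $\Gamma$.

At a smooth point, $\mathcal A$ is a non-zero product of a right and a left null vector. Near $\mathbf v_{l'}$ the first $p$
entries of these vectors are asymptotically proportional to the positive vectors $(U_{kl'})_k$ and $(V_{kl'})_k$. The remaining
entries are then non-zero too. So no entry of $\mathcal A$ vanishes identically on a component of $\Gamma$.

The entry $\mathcal A_{k,p+l}$ has bidegree $(p-1,q-1)$, so it meets $\Gamma$ in
\[
p(q-1)+q(p-1)=2(p-1)(q-1)+(p-1)+(q-1)
\]
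points. Its coefficient of $\beta^{q-1}$ is $U_{kl}\prod_{j\ne k}(\alpha-a_j)$, so it vanishes at $\mathbf u_j$ for $j\ne k$. Likewise
it vanishes at $\mathbf v_j$ for $j\ne l$. Each singular point found above counts at least twice. Hence there are no further zeros.
Moreover, on each branch through one of these singular points, the order of $\mathcal A_{k,p+l}$ equals the multiplicity of the branch.

It follows that $\mathcal A_{k,p+l}/\mathcal A_{k',p+l}$ has divisor $\mathbf u_{k'}-\mathbf u_k$ on the normalization of $\Gamma$. So all
$\mathbf u_k$ lie on one rational component, and $\Gamma$ is irreducible and rational. (For $p=1$ this is clear, since $\Gamma$ is a graph.)

Choose a real coordinate $w$ on the normalization, in which $\mathbf u_k$ and $\mathbf v_l$ have finite values $u_k$ and $v_l$. The first
$p$ entries of the right null vector are proportional to constants times $1/(w-u_k)$. Evaluating at $v_l$, we see that $U_{kl}(v_l-u_k)$
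is a matrix of rank one. The same holds for $V$. Since $U$ is positive, no pair of the $u_k$ separates a pair of the $v_l$ on the circle
$\R\cup\{\infty\}$. So we may take $u_k<v_l$ for all $k,l$, and the orientation is still free. After a gauge transformation,
\[
U_{kl}=V_{kl}=\sqrt{x_ky_l}/(v_l-u_k),\qquad x_k,y_l>0 .
\]

The functions $\alpha$ and $\beta$ have the form \eqref{param}, and \eqref{asymptotes} gives \eqref{system}. For real $\beta$ the matrix $L(\beta)$ is
now symmetric, so $\alpha$ is real as well. If $\beta(w)$ were real at a non-real $w$, there would be a whole curve of points $w$ with the same image
as $\bar w$. This is impossible. So all $r_k$ have the same sign, which we make positive by the choice of orientation. Then $s_l>0$ by
\eqref{system}.

Finally, $x_ky_l/(v_l-u_k)^2$ and $r_ks_l/(v_l-u_k)^2$ are two diagonal scalings of one positive matrix, with the same row and column sums. They
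are equal by the uniqueness part of Sinkhorn's theorem \cite{Sin}.
\end{proof}

\subsection{Separation of consecutive components}

\begin{lemma}\label{lemsep}
The blocks of Proposition~\ref{propblock} satisfy \eqref{gap}.
\end{lemma}

\begin{proof}
Work in a gauge in which the limit has $U=V$, and let $l_0=\max J_j$. The ratio $|f_{I_{j+1}}|/|f_{I_j}|$ of Euclidean norms tends to $0$ at
$b_{l_0}$ and to $\infty$ at $b_{l_0+1}$, by Proposition~\ref{proplax}(b). So it equals $1$ at some $\beta_n$ in between. Scale $\phi=f(\beta_n)$ so that it
is positive and both norms are $1$. The other entries of $\phi$ tend to $0$. Indeed, for $k'<I_j$ and $k\in I_j$ we have
$\phi_{k'}/\phi_k\le U_{k'l_0}/U_{kl_0}\to0$, and similarly above $I_{j+1}$.

Since $f_{k'}/f_k$ increases for $k<k'$, the numbers $(L(\beta_n)\phi)_k/\phi_k$ increase with $k$. Hence there is $\alpha_n$ such that
\[
L(\beta_n)\phi\le\alpha_n\phi\ \text{ on }I_j,\qquad L(\beta_n)\phi\ge\alpha_n\phi\ \text{ on }I_{j+1}.
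\]
Pass to a subsequence along which $\phi$ and $\beta_n$ converge. If $\beta_n\to b_{l_0}$, the first inequality gives
$\liminf\alpha_n(\beta_n-b_{l_0})>0$ and the second gives $\limsup\alpha_n(\beta_n-b_{l_0})\le0$. The other endpoint is excluded in the same way. So
$\beta_n$ tends to an interior point $\beta$, and $\alpha_n$ is bounded. Pair the limiting inequalities with the positive eigenvectors of the two
blocks. This gives $\alpha_j^+(\beta)\le\alpha^-_{j+1}(\beta)$.
\end{proof}

\section{Proofs of Theorems \ref{thchain}, \ref{thdensity} and \ref{threc}}\label{secproofs}

\subsection{Proof of Theorem \ref{thchain}}

Existence follows from Section~\ref{seclimit}. For uniqueness, attach to a chain the block diagonal matrix $U=V$ given by \eqref{cauchy}, and the
polynomial \eqref{defP}. By \eqref{null}, the irreducible components of $\Gamma=\{P=0\}$ are the rational curves parametrized by the blocks.

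For each $l<q$, the real part of $\Gamma$ contains a \emph{horizontal arc} in the strip $b_l<\beta<b_{l+1}$, running from $\alpha=-\infty$ to
$\alpha=+\infty$. Inside a block it is the image of $(v_{l+1},v_l)$. At the $j$th cut, \eqref{gap} gives a point where the graphs of $\alpha^+_j$ and
$\alpha^-_{j+1}$ meet. The arc follows $\alpha^+_j$ below this point and $\alpha^-_{j+1}$ above it.

Likewise, for each $k<p$ there is a \emph{vertical arc} in the strip $a_k<\alpha<a_{k+1}$. Inside a block it is the image of $(u_k,u_{k+1})$. At a cut it
consists of the two remaining half-graphs. A point that lies on both a horizontal and a vertical arc has two preimages in the normalization, so it is a
singular point of $\Gamma$.

Suppose that there are two different chains, with polynomials $P$ and $\tilde P$. If they have a common cut, we restrict to one side of it where they
differ. So we may assume that there is no common cut. Then $P$ and $\tilde P$ have no common factor, since a common factor would be a common block.

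By partial fractions,
\[
P=\prod_k(\alpha-a_k)\prod_l(\beta-b_l)\,\Bigl(1-\sum_{k,l}\frac{\varpi_{kl}}{(\alpha-a_k)(\beta-b_l)}\Bigr)
\]
for some matrix $\varpi$. Expanding \eqref{defP} at infinity shows that $\varpi$ has row sums $\mu_k$ and column sums $\nu_l$. The same holds for $\tilde P$. So
$P-\tilde P$ has bidegree at most $(p-2,q-2)$. It is not zero, so $p,q\ge2$. Hence $\Gamma$ and $\tilde\Gamma$ have at most
\[
p(q-2)+q(p-2)=2(p-1)(q-1)-2
\]
finite intersections, counted with multiplicity.

On the other hand, consider one of the $(p-1)(q-1)$ rectangles $(a_k,a_{k+1})\times(b_l,b_{l+1})$. In it the horizontal arc of $\Gamma$ meets the vertical arc of
$\tilde\Gamma$, and the vertical arc of $\Gamma$ meets the horizontal arc of $\tilde\Gamma$. If these two points coincide, they give a singular point of $\Gamma$, which
counts at least twice. So there are at least $2(p-1)(q-1)$ intersections, a contradiction. \qed

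\subsection{Proof of Theorem \ref{threc}}

Let $U^*$ be the block diagonal matrix of the chain. By Section~\ref{seclimit} and uniqueness, every element of $\cX$ has $(U^*,U^*)$ as a limit of gauge transforms.
By compactness, along every sequence whose data converge to $d$ we have
\begin{equation}\label{conv}
(U,V)\to(U^*,U^*)\quad\text{in a suitable gauge.}
\end{equation}
Within a block, \eqref{param}--\eqref{cauchy} give
\begin{equation}\label{UUT}
(U^*U^{*T})_{kk'}=\sqrt{r_kr_{k'}}\,\frac{a_k-a_{k'}}{u_k-u_{k'}},\qquad
(U^{*T}U^*)_{ll'}=\sqrt{s_ls_{l'}}\,\frac{b_l-b_{l'}}{v_{l'}-v_l}.
\end{equation}
The theorem now follows from Proposition~\ref{proplink}(a). \qed

\subsection{Proof of Theorem \ref{thdensity}}

By \eqref{conv} and Proposition~\ref{proplink}(b), all moments converge, and their limits grow at most geometrically. So there is a weak limit $\varrho$ with compact
support. In a block, the eigenvalues of $B+U^{*T}(z-A)^{-1}U^*$ are the values of $\beta$ at the roots of $\alpha(w)=z$. By the residue theorem,
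\[
tT\int F'\,d\varrho=\sum_{\text{blocks}}\frac1{2\pi i}\oint F(x_t(w))\,d\alpha(w),
\]
where the contour consists of small positively oriented circles around the $u_k$. For large $z$ take $F(x)=-\log(1-x/z)$ and integrate by parts. This gives
\begin{equation}\label{stieltjes}
tT\int\frac{d\varrho(x)}{z-x}=\sum_{\text{blocks}}\ \sum_{k\in I}\bigl(\alpha(w_k(z))-a_k\bigr),
\end{equation}
where $w_k(z)$ is the root of $x_t(w)=z$ near $u_k$.

For large $z$ with $\Im z>0$, these are exactly the roots in the lower half-plane. No root can cross $\R\cup\{\infty\}$ while $\Im z>0$. So \eqref{stieltjes} holds in the whole
upper half-plane, with the inner sum taken over the roots in the lower half-plane. The right-hand side is continuous up to $\R$, and real roots contribute no imaginary part.
By Stieltjes inversion, $\varrho$ has density $\sum\Im\alpha(w)/(\pi tT)$, where $w$ is as in the theorem. Since $x_t(w)$ is real, $\Im\alpha=t\,\Im(\alpha-\beta)$. \qed

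\section{Proof of Theorem \ref{thPII}}\label{secPII}

\subsection{The temperature flow}

Put $\lambda=1+\Lambda N^{-2/3}$. Replacing $(N,a)$ by $(\lambda N,a/\lambda)$ multiplies the columns of $\tau$ by powers of $\lambda$. Up to gauge, it multiplies $U$ and $V$ by
$\lambda^{-1/2}=1+o(1)$. So we may assume that $n_k/N=\mu_k+O(1/N)$ and $m_l/N=\nu_l+O(1/N)$, and that the starting points are $e^{\sigma/N}a_k$. We then need $(U,V)$ at
$\sigma=-\Lambda N^{1/3}+o(1)$. By \eqref{flow}, in a suitable gauge,
\begin{equation}\label{tflow}
\dot U=AUB+UV^TU,\qquad \dot V=-AVB-VU^TV,
\end{equation}
where $A$ contains the current starting points.

All estimates below are uniform on $|\sigma|\le CN^{1/3}$, for every fixed $C$. We freely use an estimate on a larger such window to derive one on a smaller window. The deviation
$\vartheta$ of the current data from $d$ is $O(N^{-2/3})$, and \eqref{conv} holds uniformly.

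\subsection{Linearization}

In this subsection $U=U^*$ and the data are $d$. On each block put $\gamma(w)=\gamma_0+\sum_ka_kr_k/(w-u_k)$, with a constant $\gamma_0$. There are diagonal matrices $D$ and
$D'=\diag(\gamma(v_l))$ such that
\begin{gather}
(\beta A+UU^T-D)h=\gamma h,\qquad AUB+UU^TU=DU+UD',\label{eig1}\\
(\alpha B+U^TU-D')\chi=(\alpha\beta-\gamma)\chi.\label{eig2}
\end{gather}
The first identity follows from \eqref{UUT} by partial fractions. The second is its value at $w=v_l$. The third follows by applying $U^T$ to the first and using the second and
\eqref{null}.

So $(U^*,U^*)$ is an equilibrium of the frozen flow \eqref{tflow}, in the gauge that moves with velocities $D$ and $D'$. The linearized equations are
\[
\dot{\delta U}=\mathcal K\,\delta U+\mathcal C\,\delta V,\qquad
-\dot{\delta V}=\mathcal K\,\delta V+\mathcal C\,\delta U,
\]
with the symmetric operators
\[
\mathcal KX=AXB+(UU^T-D)X+X(U^TU-D'),\qquad \mathcal CX=UX^TU .
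\]
Let $w$ and $\tilde w$ be points of the same or of different blocks, with $\beta(w)=\beta(\tilde w)$. Mark values at $\tilde w$ by a tilde, and extend all vectors by zero. Then
\eqref{null}, \eqref{eig1} and \eqref{eig2} give
\begin{equation}\label{key}
\mathcal K(h\tilde\chi^T)-\mathcal C(\tilde h\chi^T)
=(\gamma-\tilde\gamma)\,h\tilde\chi^T+(\tilde\alpha-\alpha)\,h\,(U^T\tilde h)^T .
\end{equation}
In particular, if also $\alpha=\tilde\alpha$, then $(\delta U,\delta V)=(-h\tilde\chi^T,\tilde h\chi^T)$ is an eigenvector of the linearized flow with eigenvalue $\gamma-\tilde\gamma$.

Where $h$ has one sign, $\gamma$ is the simple largest eigenvalue of $\beta A+UU^T-D$ on the block. Call this eigenvalue $\gamma_j(\beta)$. Its derivative is $h^TAh/|h|^2$, so
$\gamma_{j+1}-\gamma_j$ is strictly increasing. We choose the constants $\gamma_0$ so that $\gamma_j(\beta_j^*)=\gamma_{j+1}(\beta_j^*)$ for all $j$.

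For $i<i'$, let $\cL_{ii'}$ be the restriction of $\mathcal K+\mathcal C$ to matrices supported on $(I_i\times J_{i'})\cup(I_{i'}\times J_i)$. Let $\Sigma$ act as $+1$ on the first piece and as $-1$
on the second. Write $\cL_j=\cL_{j,j+1}$. These operators are irreducible and have non-negative off-diagonal entries.

\begin{lemma}\label{lemspec} (Spectrum)
\begin{enumerate}
\item[\rm(a)] Within a block, consider the variations that preserve the row and column sums of $(U_{kl}V_{kl})$, modulo gauge. On this space the linearized flow has only real, non-zero eigenvalues.
\item[\rm(b)] If $g_j>0$, then $\cL_j$ is negative definite. If $g_j=g_{j+1}=0$, then $\cL_{j,j+2}$ is negative definite.
\item[\rm(c)] If $g_j=0$, then $\cL_j\le0$. Its kernel is spanned by the positive vector $\Xi_j=-h\tilde\chi^T+\tilde h\chi^T$, formed at the point of tangency with the normalization of
Theorem~\ref{thPII}. The eigenvalues of $\Sigma\cL_j$ are real, and $0$ has a single Jordan block, of size two.
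\end{enumerate}
\end{lemma}

\begin{proof}
(a) The space has dimension $2(|I|-1)(|J|-1)$. The horizontal and vertical arcs of the block cross in $(|I|-1)(|J|-1)$ points. By the genus formula these are ordinary nodes, and there are no
other singular points. Let $w,\tilde w$ be the two preimages of a node. On the horizontal arc $h$ has one sign, and on the vertical arc it does not. So $\gamma\ne\tilde\gamma$, and the node gives two
eigenvectors with non-zero real eigenvalues. They preserve the row and column sums, because these sums are conserved by the flow.

To see that they are independent modulo gauge, use the form $\langle\delta U,\delta V'\rangle-\langle\delta V,\delta U'\rangle$. Gauge variations pair to zero with all variations that preserve the sums. We have
\[
h(w)^Th(w')=-\frac{\beta(w)-\beta(w')}{w-w'},\qquad \chi(w)^T\chi(w')=\frac{\alpha(w)-\alpha(w')}{w-w'} .
\]
It follows that eigenvectors from different nodes pair to $0$. The two from one node pair to $\pm(\alpha'(w)\beta'(\tilde w)-\alpha'(\tilde w)\beta'(w))\ne0$. So they form a basis.

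(b) Take $w$ on the graph of $\alpha_i^+$ and $\tilde w$ on the graph of $\alpha^-_{i'}$, at a common $\beta$ with $\gamma_i(\beta)=\gamma_{i'}(\beta)$. With $h,\tilde h>0$ we have $\chi>0>\tilde\chi$. So
$\Xi=-h\tilde\chi^T+\tilde h\chi^T$ is positive. By \eqref{key}, $\cL_{ii'}\Xi$ is $\alpha^+_i(\beta)-\alpha^-_{i'}(\beta)$ times a positive vector. By Perron-Frobenius, the top eigenvalue of $\cL_{ii'}$ is simple and has the
sign of this factor.

For $(i,i')=(j,j+1)$ the factor is $-g_j$. For $(j,j+2)$, the equation $\gamma_j=\gamma_{j+2}$ has its root $\beta$ in $(\beta_j^*,\beta_{j+1}^*)$. There
$\alpha_j^+(\beta)<\alpha^+_j(\beta_j^*)<a_k<\alpha^-_{j+2}(\beta^*_{j+1})<\alpha^-_{j+2}(\beta)$ for $k\in I_{j+1}$, so the factor is negative.

(c) The first two claims follow from the argument for (b). If $\Sigma\cL_jX=\lambda X$ with $\lambda$ non-real, then $\langle\cL_jX,X\rangle=\lambda\langle\Sigma X,X\rangle$ forces both sides to vanish. Then $\cL_jX=0$, which is absurd.
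Since $|\chi|^2/|h|^2=-d\alpha/d\beta$, tangency gives $\langle\Sigma\Xi_j,\Xi_j\rangle=0$. So there is $\Xi_j'$ with $\Sigma\cL_j\Xi'_j=\Xi_j$. The Jordan chain stops there, because
$\langle\Sigma\Xi_j',\Xi_j\rangle=\langle\cL_j\Xi'_j,\Xi'_j\rangle<0$.
\end{proof}

Adding a multiple of $\Xi_j$ to $\Xi'_j$, we arrange that $\langle\Sigma\Xi'_j,\Xi'_j\rangle=0$.

\subsection{Reduction to a Riccati system}

Return to finite $n$. By \eqref{conv} and the implicit function theorem, we can choose a gauge, depending on $\sigma$, with the following properties. The diagonal blocks of $U$ and $V$ are close to those of $U^*$. Those
of $U-V$ are orthogonal to the gauge directions $((G_k+G'_l)U^*_{kl})$. This fixes the gauge up to one scalar per block, and these scalars act only on the off-diagonal blocks. We choose them so that the diagonal terms added
to \eqref{tflow} have the same traces on each block as those given by $D$ and $D'$. These terms are then smooth functions of $\vartheta$, the diagonal blocks, and products of entries along closed paths.

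Let $\eta$ collect the components of the diagonal blocks of $U-U^*$ and $V-U^*$ that are orthogonal to the gauge directions. The remaining components are determined by the row and column sums. With subscripts denoting blocks,
put
\[
X_{ii'}=U_{ii'}+V_{i'i},\qquad Y_{ii'}=V_{ii'}+U_{i'i},\qquad i<i',
\]
and $X_j=X_{j,j+1}$, $Y_j=Y_{j,j+1}$. The $2\times2$ minors of $U$ and $V$ are positive, and the diagonal blocks are bounded below. Therefore
\begin{equation}\label{far}
|X_{ii'}|\le C\prod_{i\le j<i'}|X_j|,\qquad |Y_{ii'}|\le C\prod_{i\le j<i'}|Y_j| .
\end{equation}
Put $e=|\eta|+|\vartheta|+\sum_j|X_j||Y_j|$, so that $e\to0$ by \eqref{conv}. Every monomial in the equation for $X_j$ corresponds to a path from block $j$ to block $j+1$. Hence \eqref{far} gives
\begin{equation}\label{lin}
\Sigma\dot X_j=\cL_jX_j+O(e|X_j|),\qquad -\Sigma\dot Y_j=\cL_jY_j+O(e|Y_j|).
\end{equation}
Subtracting the column sums below the $j$th cut from the row sums below it gives
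\begin{equation}\label{momentum}
\langle\Sigma X_j,Y_j\rangle=\delta_j+O(e|X_j||Y_j|).
\end{equation}
Here $\delta_j=O(1/N)$, and $\delta_j=0$ at a critical cut by hypothesis.

The next lemma and Section~\ref{secend} use a standard rescaling at a weighted maximum, as in \cite{PQS}.

\begin{lemma}\label{lemdir}
If $g_j>0$, then $|X_j||Y_j|=O(1/N)$. If $g_j=0$, then $X_j/|X_j|$ and $Y_j/|Y_j|$ tend to $\Xi_j/|\Xi_j|$, and the logarithmic derivatives of $|X_j|$ and $|Y_j|$ tend to $0$.
\end{lemma}

\begin{proof}
Shift $\sigma$ and normalize $X_j$ and $Y_j$ at the new origin. By \eqref{lin}, limits are non-zero, non-negative solutions on $\R$ of $\Sigma\dot X=\cL_jX$ and $-\Sigma\dot Y=\cL_jY$. All exponents of these equations are real.

Let $g_j>0$. Maximize $|X_j||Y_j|$ times the cube of the distance to the ends of the window. It suffices to show that this maximum is bounded. If it is not, then $N|X_j||Y_j|\to\infty$ at the maximizer. We obtain limits with $|X||Y|$
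bounded on $\R$, and with $\langle\Sigma X,Y\rangle=0$ by \eqref{momentum}. Comparing the extreme exponents at $\pm\infty$ shows that $X=e^{\lambda\sigma}X(0)$ and $Y=e^{-\lambda\sigma}Y(0)$. Both $X(0)$ and $Y(0)$ are non-negative null vectors of
$\cL_j-\lambda\Sigma$, so they are proportional. But then $0=\lambda\langle\Sigma X,X\rangle=\langle\cL_jX,X\rangle<0$.

Let $g_j=0$. The leading term of $X$ at $+\infty$ or $-\infty$ gives a non-negative null vector of $\cL_j-\lambda\Sigma$, so $\cL_j-\lambda\Sigma\le0$. Since $\langle(\cL_j-\lambda\Sigma)\Xi_j,\Xi_j\rangle=0$, the vector $\Xi_j$ is a null vector too, and
$\lambda=0$. So $X$ is a combination of $\Xi_j$ and $\Xi'_j+\sigma\Xi_j$. As it is non-negative on $\R$, it is a constant multiple of $\Xi_j$. The same holds for $Y$.
\end{proof}

For each critical cut write
\[
X_j=x_j(\Xi_j+\mathsf v_j\Xi'_j+X_j^\perp),\qquad
Y_j=y_j(\Xi_j+\tilde{\mathsf v}_j\Xi'_j+Y_j^\perp),\qquad \rho_j=\sqrt{x_jy_j},
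\]
where $X_j^\perp$ and $Y_j^\perp$ lie in the spectral subspace of the non-zero eigenvalues of $\Sigma\cL_j$. By Lemma~\ref{lemdir}, the terms after $\Xi_j$ tend to $0$. Put $m^2=N^{-2/3}+\sum\rho_j^2$. Here and below, sums over cuts run over
the critical cuts.

\begin{lemma}\label{lemric}
There are linear forms $\ell_j$ and constants $C_{ji}$, depending only on $d$, such that
\begin{equation}\label{riccati}
\dot\rho_j=\rho_j\bigl(\mathsf v_j+O(m^2)\bigr),\qquad
\dot{\mathsf v}_j=-\mathsf v_j^2+\ell_j(\vartheta)+\sum_iC_{ji}\rho_i^2+o(m^2).
\end{equation}
\end{lemma}

\begin{proof}
We use the following consequence of variation of constants. Let $H$ have no imaginary eigenvalues. Let $z$ be bounded and satisfy $\dot z=(H+o(1))z+\phi$, where $\phi=O(m^2)$. Since $\dot m/m\to0$ by Lemma~\ref{lemdir}, and since boundary
terms are exponentially small on a smaller window, $z=O(m^2)$. If moreover $\phi=\phi_0+o(m^2)$ with $\dot\phi_0=o(m^2)$, then $z=-H^{-1}\phi_0+o(m^2)$. The same holds with $1$ in place of $m^2$.

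By Lemmas \ref{lemspec}(a) and \ref{lemdir} and by \eqref{far}, this applies to $\eta$. The forcing $\phi_0$ is linear in $\vartheta$ and the $\rho_i^2$. Hence $e=O(m^2)$, and up to $o(m^2)$ the diagonal blocks of $U-U^*$ and $V-U^*$ are linear in $\vartheta$
and the $\rho_i^2$. By \eqref{lin}, it also gives $X_j^\perp,Y_j^\perp=O(m^2)$.

If cuts $j$ and $j+1$ are both critical, then $z=X_{j,j+2}/(x_jx_{j+1})$ is bounded by \eqref{far}. It satisfies $\dot z=\Sigma\cL_{j,j+2}z+\phi_0+o(1)$, where the constant $\phi_0$ comes from the terms bilinear in $X_j$ and $X_{j+1}$. By
Lemma~\ref{lemspec}(b), $z$ tends to a constant.

Now consider the remainder in the equation \eqref{lin} for $X_j$. Up to $O(e^2|X_j|)$, it consists of two kinds of terms. The first kind is $X_j$ times a term linear in $\vartheta$, the deviations of the diagonal blocks and the $X_i\otimes Y_i$. The
second kind is bilinear in $X_{j,j+2}$ and $Y_{j+1}$, or in $X_{j-1,j+1}$ and $Y_{j-1}$. Terms that involve a cut with large separation are $O(|X_j|/N)$. So the remainder equals $x_j$ times a linear function of $\vartheta$ and the $\rho_i^2$, up to
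$o(m^2x_j)$. Taking components along $\Xi_j$ and $\Xi'_j$ gives
\[
\dot x_j=x_j(\mathsf v_j+O(m^2)),\qquad
\frac{d}{d\sigma}(x_j\mathsf v_j)=x_j\Bigl(\ell_j(\vartheta)+\sum_iC_{ji}\rho_i^2+o(m^2)\Bigr).
\]
This proves the second equation of \eqref{riccati}. Similarly $\dot y_j=y_j(-\tilde{\mathsf v}_j+O(m^2))$. The spectral subspaces are orthogonal for $\langle\Sigma\cdot,\cdot\rangle$, so \eqref{momentum} gives $\mathsf v_j+\tilde{\mathsf v}_j=O(m^2)$. This proves the
first equation.
\end{proof}

\subsection{Evaluation of the constants}\label{secconst}

We first show that a block depends analytically on its data, subject to $\sum_I\mu_k=\sum_J\nu_l$. For a variation of the parameters in \eqref{param}, consider the rational differential $\delta\alpha\,d\beta-\delta\beta\,d\alpha$. Its polar part at $u_k$ is that
of $(\delta a_k+\delta\mu_k/\beta)\,d\beta$, and similarly at $v_l$. If the data do not vary, the differential vanishes. Since the curve is immersed, the variation then comes from a holomorphic vector field, that is, from a M\"obius change of $w$. Blocks and
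their data both depend on $2(|I|+|J|)-1$ parameters, so the inverse function theorem applies.

If only the $a_k$ vary, the differential is $-\sum\delta a_kh_k^2\,dw$. As $d\beta=-|h|^2dw$, the variation of $\alpha$ at fixed $\beta$ is $\sum\delta a_kh_k^2/|h|^2$. Let $g'_j(\vartheta)$ be the differential of $g_j$ on data that are balanced in each block. Along the
temperature flow we conclude that
\begin{equation}\label{gprime}
g'_j(\vartheta)=\Delta_j\sigma/N+O(1/N),
\end{equation}
where we discard the variation of the masses, which is $O(1/N)$.

\begin{lemma}\label{lemconst}
For balanced $\vartheta$ we have $\ell_j(\vartheta)=2\Delta_j^2g'_j(\vartheta)/\kappa_j$. Moreover $C_{jj}=2\Delta_j^2$, and $C_{ji}=0$ for $i\ne j$.
\end{lemma}

\begin{proof}
We test \eqref{riccati} on explicit solutions of the frozen flow with data $d+\vartheta$, where $\vartheta=O(\eps)$. In these solutions $\eta$, $\mathsf v_j$ and the $\rho_i^2=O(\eps)$ are constant. They satisfy \eqref{far}, and $X_j$ has direction $\Xi_j+o(1)$. The derivation of the
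second equation in \eqref{riccati} applies to them with $m^2=\eps$. It gives
\begin{equation}\label{test}
\mathsf v_j^2=\ell_j(\vartheta)+\sum_iC_{ji}\rho_i^2+o(\eps).
\end{equation}

\emph{Step 1.} Take the blocks for balanced data with $g_j'(\vartheta)$ positive and of order $\eps$. The graphs of $\alpha_j^+$ and $\alpha^-_{j+1}$ meet at two values of $\beta$, at distance $2\sqrt{2g'_j(\vartheta)/\kappa_j}+O(\eps)$. By \eqref{key}, each gives an exponential solution
with $Y_j=0$. It solves the full equation, which is linear in the off-diagonal part when $Z$ is block triangular. Since $(\gamma_{j+1}-\gamma_j)'(\beta_j^*)=\Delta_j$, the two values of $\mathsf v_j$ differ by $2\Delta_j\sqrt{2g_j'(\vartheta)/\kappa_j}+O(\eps)$. By \eqref{test} their squares
agree up to $o(\eps)$. So both squares are $2\Delta_j^2g_j'(\vartheta)/\kappa_j+o(\eps)$, which determines $\ell_j$.

\emph{Step 2.} We join blocks $j$ and $j+1$ by the plumbing construction \cite{Fay}. Choose their coordinates so that the point of tangency $(\alpha^*,\beta^*)$ is at $w=0$, with $\beta_j'(0)=\beta'_{j+1}(0)=-1$. We may take $u_k<0<v_l$ in block $j$, and $u_k<v_l<0$ in
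block $j+1$. By tangency, $\alpha'_j(0)=\alpha'_{j+1}(0)$. For small $\eps>0$ the functions
\begin{equation}\label{plumb}
\alpha_j(w)+\alpha_{j+1}(-\eps/w)-\alpha^*,\qquad \beta_j(w)+\beta_{j+1}(-\eps/w)-\beta^*
\end{equation}
form a single block, for data $d+\vartheta$ with $\vartheta=O(\eps)$. Its matrix \eqref{cauchy} has the same diagonal blocks as $U^*$, and $X_j=Y_j=\sqrt\eps\,(\Xi_j+O(\eps))$. So $\vartheta$ is balanced up to $O(\eps^2)$. By \eqref{eig1} this matrix is an equilibrium up to gauge, and
\eqref{test} gives $\ell_j(\vartheta)+C_{jj}\eps=o(\eps)$.

To compute $g'_j(\vartheta)$, substitute $w+\eps/w$ for $w$ in \eqref{plumb}. Away from $w=0$, and up to $O(\eps^2)$, we obtain
\[
\alpha_j(w)+\eps\,\frac{\alpha_j'(w)-\alpha_j'(0)}w,\qquad
\beta_j(w)+\eps\,\frac{\beta_j'(w)-\beta_j'(0)}w .
\]
The correction terms are regular at $0$ and at $\infty$. They have at most double poles, at the $v_l$ and the $u_k$ respectively. So they are a first order variation of block $j$ within the family \eqref{param}. The data are read off near the poles, so this variation
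has the same data as \eqref{plumb} to first order. At $w=0$ it changes $\alpha$, at fixed $\beta$, by
\[
\eps\Bigl(\alpha_j''(0)-\frac{\alpha'_j(0)}{\beta_j'(0)}\beta_j''(0)\Bigr)=\eps\,(\alpha_j^+)''(\beta^*).
\]
By symmetry, the change for block $j+1$ is $\eps(\alpha^-_{j+1})''(\beta^*)$. Hence $g'_j(\vartheta)=-\kappa_j\eps$ to first order, and $C_{jj}=2\Delta_j^2$.

\emph{Step 3.} Let $i\ne j$. Plumb the $i$th cut as in Step 2. Then shift all starting points above the $j$th cut by a large multiple of $\eps$, so that $g_j'(\vartheta)$ is positive and of order $\eps$. Away from its neck, the plumbed curve agrees up to $O(\eps^2)$ with the two separate
blocks for the same data. So Step 1 applies without change at the $j$th cut, and gives $\mathsf v_j^2=\ell_j(\vartheta)+o(\eps)$. Since $\rho_i^2=\eps+o(\eps)$, \eqref{test} gives $C_{ji}=0$.
\end{proof}

\subsection{Completion of the proof}\label{secend}

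By \eqref{gprime} and Lemma~\ref{lemconst}, the second equation of \eqref{riccati} reads
\[
\dot{\mathsf v}_j=-\mathsf v_j^2+2\Delta_j^2\Bigl(\frac{\Delta_j\sigma}{\kappa_jN}+\rho_j^2\Bigr)+o(m^2).
\]
We claim that $\mathsf m=\sum(\rho_j+|\mathsf v_j|)$ is $O(N^{-1/3})$. Maximize $\mathsf m$ times the distance to the ends of the window. If the maximum is unbounded, then $N^{1/3}\mathsf m\to\infty$ at the maximizer. Rescale $\rho_j$, $\mathsf v_j$ and $1/\sigma$ by this value of $\mathsf m$. In the
limit we obtain a non-zero bounded solution on $\R$ of
\[
\dot\rho_j=\mathsf v_j\rho_j,\qquad \dot{\mathsf v}_j=-\mathsf v_j^2+2\Delta_j^2\rho_j^2,\qquad \rho_j\ge0 .
\]
Then $\ddot\rho_j=2\Delta_j^2\rho_j^3$, so $\rho_j$ is convex and bounded, and hence zero. The only solution of $\dot{\mathsf v}_j=-\mathsf v_j^2$ on $\R$ is zero. This contradiction proves the claim.

Put $\omega=(2/(\kappa_jN))^{1/3}$ and $\xi=\omega\Delta_j\sigma$. Along subsequences, $\rho_j/\omega$ and $\mathsf v_j/(\omega\Delta_j)$ converge locally uniformly in $\xi$ to a solution on $\R$ of
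\[
\mathsf y'=\mathsf v\mathsf y,\qquad \mathsf v'=-\mathsf v^2+\xi+2\mathsf y^2,\qquad \mathsf y\ge0 .
\]
If $\mathsf y\equiv0$, then $\exp\int\mathsf v$ is a positive solution of Airy's equation on $\R$, which is impossible. So $\mathsf y$ is a positive solution of Painlev\'e II on $\R$.

For $\xi>0$ we have $\mathsf y''\ge2\mathsf y^3$. So $\mathsf y$ decreases to $0$, since it would otherwise blow up. By \cite{HM}, a positive solution that tends to $0$ at $+\infty$ is asymptotic to $c\,\mathrm{Ai}$ for some $c>0$. It has zeros if $c<1$, and a real pole if $c>1$. Hence
$\mathsf y=\mathsf q$. At $\sigma=-\Lambda N^{1/3}+o(1)$ we obtain
\[
x_jy_j=\omega^2\bigl(\mathsf q(\xi_j)^2+o(1)\bigr).
\]

Finally let $k\in I_j$, $k'\in I_{j+1}$, $l\in J_j$ and $l'\in J_{j+1}$. We have $X_j\sim x_j\Xi_j$ and $Y_j\sim y_j\Xi_j$. Using \eqref{null} and \eqref{far}, we find
\begin{gather*}
U_{kl'}V_{kl'}\sim x_jy_jh_k^2\chi_{l'}^2,\qquad U_{k'l}V_{k'l}\sim x_jy_jh_{k'}^2\chi_l^2,\\
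(UV^T)_{kk'}\sim x_j(a_{k'}-a_k)h_kh_{k'},\qquad (V^TU)_{ll'}\sim x_j(b_l-b_{l'})\chi_l\chi_{l'} .
\end{gather*}
The entries $(UV^T)_{k'k}$ and $(V^TU)_{l'l}$ satisfy the last two formulas with $y_j$ in place of $x_j$. The theorem follows from Proposition~\ref{proplink}(a). \qed

\section{Proofs of Propositions \ref{proplax} and \ref{proplink}}\label{secalg}

\subsection{Proof of Proposition \ref{proplax}}

Write $\partial=N^{-1}d/dy$, and let $\mathcal E_\vn$ be the span of the $y^je^{Na_ky}$, $j<n_k$. A non-zero element of $\mathcal E_\vn$ has at most $|\vn|-1$ real zeros, counted with multiplicity. Put $\epsilon_k=(-1)^{n_{k+1}+\cdots+n_p}$ and
$\epsilon'_l=(-1)^{m_{l+1}+\cdots+m_q}$. Define two families of functions.
\begin{itemize}
\item $f_k\in\mathcal E_{\vn+\ve_k}$ vanishes to order $m_l$ at each $b_l$, and its coefficient of $y^{n_k}e^{Na_ky}$ is $\epsilon_k$.
\item $\varphi_l\in\mathcal E_\vn$ vanishes to the orders $\vm-\ve_l$ at the ending points, and $\partial^{m_l-1}\varphi_l(b_l)=\epsilon'_l$.
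\end{itemize}
By Cramer's rule, $\partial^{m_l}f_k(b_l)=\epsilon'_lU_{kl}$, and the coefficient of $y^{n_k-1}e^{Na_ky}$ in $\varphi_l$ is $\epsilon_kV_{kl}$.

Let $I$ and $J$ be sets of equal size, and write $\ve_I=\sum_{k\in I}\ve_k$. By Sylvester's identity, the corresponding minor of $U$ is $\tau(\vn+\ve_I,\vm+\ve_J)/\tau(\vn,\vm)$. By Jacobi's formula for minors of an inverse, that of $V$ is
$\tau(\vn-\ve_I,\vm-\ve_J)/\tau(\vn,\vm)$. So all minors are positive.

The function $(\partial-a_k)f_k$ lies in $\mathcal E_\vn$ and vanishes to order $m_l-1$ at each $b_l$. So it is a combination of the $\varphi_l$. The function $(y-b_l)\varphi_l$ has all degrees raised by at most one, and vanishes to the orders $\vm$. So it is a combination of the
$f_k$. Reading off the coefficients, we get
\begin{equation}\label{ode}
(\partial-A)f=U\varphi,\qquad (y-B)\varphi=V^Tf,
\end{equation}
and hence $\partial f=L(y)f$. Comparing coefficients of $y^{n_k-1}e^{Na_ky}$ in the first equation gives the row sums. Applying $\partial^{m_l}$ at $b_l$ to the second gives the column sums. This proves (a). The first equation also shows that, for $k'\ne k$, the coefficient of
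$y^{n_{k'}-1}e^{Na_{k'}y}$ in $f_k$ is $\epsilon_{k'}S_{kk'}/(a_{k'}-a_k)$.

The function $f_k$ has no real zeros other than the prescribed ones. So $f_{k'}/f_k$ is smooth and non-zero on $\R$, with the stated values at the $b_l$. A combination $f_{k'}-cf_k$ lies in $\mathcal E_{\vn+\ve_k+\ve_{k'}}$, so it has at most one further zero. Hence the ratio is
injective. If $q\ge2$, the positivity of the $2\times2$ minors of $U$ shows that it increases. This proves (b).

For $k'\ne k$, the same comparison of leading coefficients gives
\[
\frac1N\frac{\partial f_k}{\partial a_{k'}}=\frac{S_{kk'}}{a_{k'}-a_k}f_{k'},\qquad
\frac1N\frac{\partial\varphi_l}{\partial a_{k'}}=V_{k'l}f_{k'} .
\]
These determine the derivatives of $U_{kl}$ and $V_{kl}$ with respect to $a_{k'}$. A common shift of all $a_k$ by $c$ multiplies $U_{kl}$ by $e^{Ncb_l}$ and $V_{kl}$ by $e^{-Ncb_l}$. This determines the derivatives with respect to $a_k$, and (c) follows. \qed

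\subsection{Proof of Proposition \ref{proplink}}

Define
\[
(\mathcal HQ)(y)=e^{-\frac{Nty^2}{2(1-t)}}\int_\R Q(x)e^{-\frac N{2(1-t)}(x^2-2xy)}\,dx .
\]
Then $\mathcal H(x^jw_{1,k})=\Gamma_k((ty)^j+\cdots)e^{Na_ky}$, with a constant $\Gamma_k\ne0$. A function $Q$ is orthogonal to the $x^jw_{2,l}$, $j<m$, exactly when $\mathcal HQ$ vanishes to order $m$ at $b_l$. In that case
$\partial^m\mathcal HQ(b_l)=\Gamma'_l(1-t)^{-m}\int Qx^mw_{2,l}\,dx$, with a constant $\Gamma_l'\ne0$.

(a) We use the solution of the Riemann-Hilbert problem given in \cite{DaK}. Let $Q_k$ be the linear form in the $w_{1,k'}$ with indices $(\vn+\ve_k,\vm)$ whose $k$th polynomial is monic. Then $c_{k,p+l}=-\frac1{2\pi i}\int Q_kx^{m_l}w_{2,l}\,dx$. Let $\tilde Q_l$ be the form with indices
$(\vn,\vm-\ve_l)$ and $\int\tilde Q_lx^{m_l-1}w_{2,l}\,dx=1$. Then $c_{p+l,k}$ is $-2\pi i$ times the coefficient of $x^{n_k-1}w_{1,k}$ in $\tilde Q_l$. We have
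\[
\mathcal HQ_k=\epsilon_k\Gamma_kt^{n_k}f_k,\qquad \mathcal H\tilde Q_l=\epsilon'_l\Gamma'_l(1-t)^{1-m_l}\varphi_l .
\]
This gives the formulas for $c_{k,p+l}$ and $c_{p+l,k}$, up to a diagonal conjugation. The other two follow from the scalar product relations of \cite[Section 5.4]{DK}:
\begin{align*}
\sum_lc_{k,p+l}c_{p+l,k'}&=(1-t)(a_{k'}-a_k)c_{k,k'},\\
\sum_kc_{p+l,k}c_{k,p+l'}&=t(b_{l'}-b_l)c_{p+l,p+l'} .
\end{align*}

(b) The map $\mathcal H$ turns multiplication by $x$ into $\hat x=(1-t)\partial+ty$. It turns $K_n$ into the projection $\Pi$ onto $\mathcal E_\vn$, along the functions that vanish to the orders $\vm$ at the ending points. Put $\delta_l(\phi)=\epsilon'_l\,\partial^{m_l}((1-\Pi)\phi)(b_l)$. Since
$\partial$ preserves $\mathcal E_\vn$, we have $[\Pi,\partial]\phi=\sum_l\delta_l(\phi)\varphi_l$. Also $[\partial,F(\hat x)]=\frac tNF'(\hat x)$. As $\Pi$ has finite rank,
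\[
\frac tN\int F'(x)K_n(x,x)\,dx=\tr\bigl([\Pi,\partial]F(\hat x)\bigr)=\sum_l\delta_l\bigl(F(\hat x)\varphi_l\bigr).
\]
Using \eqref{ode} and $[\partial,y]=1/N$, we can write
\[
F(\hat x)\varphi=F_1(\partial)\varphi+\sum_iy^iF_{2,i}f .
\]
The coefficients of the matrix polynomial $F_1$, and the matrices $F_{2,i}$, are polynomials in $1/N$ and the entries of $A,B,U,V$. Now $\delta_l$ vanishes on $\mathcal E_\vn$, and $\delta_l(y^if_k)=b_l^iU_{kl}$. So the sum equals $\sum_i\tr(F_{2,i}UB^i)$.

At $1/N=0$ the operators $\partial$ and $y$ commute. The relations \eqref{ode} are then also satisfied by the matrices $\varphi=I$ and $f=(z-A)^{-1}U$. Here $\partial$ acts as multiplication by $z$, and $y$ as right multiplication by $\mathcal B=B+V^T(z-A)^{-1}U$. Hence
\[
F((1-t)z+t\mathcal B)=F_1(z)+\sum_iF_{2,i}(z-A)^{-1}U\mathcal B^i .
\]
The coefficient of $z^{-1}$ in the trace is again $\sum_i\tr(F_{2,i}UB^i)$. A gauge transformation only rescales the $f_k$, $\varphi_l$ and $\delta_l$, so the argument holds in every gauge. \qed

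\end{document}
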